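\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\DD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\fb}{\mathfrak b}
\newcommand{\Fl}{\mathcal F\ell}
\newcommand{\dR}{\mathrm{dR}}
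\newcommand{\la}{\mathrm{la}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Hk}{Hk}
\DeclareMathOperator{\Sph}{Sph}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Lie}{Lie}

\title[Representations attached to Hodge filtrations]{Locally analytic representations of $\GL_n(\Q_p)$ attached to Hodge filtrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a supercuspidal representation of $\GL_n(\Q_p)$ and let $x$ be a Hodge filtration on its Langlands parameter. For every $n$ we attach to $(\pi,x)$, by a purely local construction, an admissible locally analytic representation. Its smooth vectors are $\pi$, its dual is Cohen--Macaulay of dimension $n(n-1)/2$, and it determines $x$. It is obtained from a sheaf on the analytic de Rham stack of the moduli of parabolic bundles on the Fargues--Fontaine curve. The main new tool is an Artin vanishing theorem on this stack.
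\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection*{Motivation}

Let $G=\GL_n(\Q_p)$ with $n\geq 2$. By Fontaine's theory, a de Rham representation of $\mathrm{Gal}(\overline{\Q}_p/\Q_p)$ with Hodge--Tate weights $0,\dots,n-1$ is described by a Weil--Deligne representation $V$ and a complete flag $x$ in $V$, the Hodge filtration. The classical local Langlands correspondence only sees $V$, and attaches to it a smooth representation $\pi$ of $G$. A central problem of the $p$-adic Langlands program is to enlarge $\pi$ to an admissible locally analytic representation that also remembers $x$.

For $n=2$ this is done in \cite{Col10}. For $n\geq 3$, patching \cite{CEG} gives candidates which depend a priori on global choices. The local constructions of \cite{Din25,BD25,He26} are assembled from parabolic inductions, so they do not reach supercuspidal $\pi$. In the supercuspidal case and for $n=2$, Breuil and Strauch proposed a model in the de Rham complex of the Drinfeld tower. Their conjecture was proved by Dospinescu and Le Bras \cite{DLB17}; see \cite{AW23,Su25} for $\GL_2$ over other fields. For larger $n$, Breuil's $\mathrm{Ext}^1$-conjecture \cite{Bre19} predicts the first layer above $\pi$.

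The analytic de Rham stack of Rodr\'iguez Camargo \cite{RC24} places equivariant $D$-modules and locally analytic representations in one six functor formalism, and by \cite{ABLRS} it is defined for diamonds. The Beilinson--Bernstein localization of a representation of $G$ then becomes a sheaf on $\Fl/G$, where $\Fl$ is the flag variety. This quotient is open in the stack $\cP$ of vector bundles on the Fargues--Fontaine curve with a flag at $\infty$, and $\cP$ carries Hecke operators. We use them to solve the above problem for all supercuspidal representations.

\begin{theorem}\label{Main}
Let $\pi$ be an irreducible supercuspidal representation of $G$ over $\overline{\Q}_p$, let $V$ be the space of its Langlands parameter and $\cB$ the variety of complete flags in $V$. There is an exact functor $\Pi$ from $D^b_{\mathrm{coh}}(\cB)$ to the derived category of solid locally analytic representations of $G$, with $\Pi(\cO_{\cB})=\pi$, such that for all $x\in\cB(\overline{\Q}_p)$ the image $\Pi(\pi,x)$ of the skyscraper sheaf $\cO_x$ has the following properties.
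\begin{enumerate}
\item It sits in degree $0$ and is an admissible locally analytic representation, defined over a finite extension of $\Q_p$. Its infinitesimal character is that of the trivial representation.
\item Its dual is Cohen--Macaulay of dimension $n(n-1)/2$.
\item Its subspace of smooth vectors is $\pi$.
\item If $\Pi(\pi,x)\cong\Pi(\pi',x')$, then $\pi\cong\pi'$ and $x=x'$.
\end{enumerate}
\end{theorem}

Since $V$ is irreducible, every flag is weakly admissible as soon as the determinant has the right slope. In particular, Theorem \ref{Main} embeds the set of de Rham representations with weights $0,\dots,n-1$ and irreducible Weil--Deligne representation into the set of admissible locally analytic representations of $G$. The dimension in (2) is the one expected for Hecke eigenspaces in completed cohomology \cite{GN22}. We therefore expect $\Pi(\pi,x)$ to be the whole representation predicted by the $p$-adic Langlands program. We do not prove local--global compatibility, nor that $\Pi(\pi,x)$ has finite length.

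\subsection*{Overview of the paper}

\subsubsection*{\S\ref{S2} Sheaves on the moduli of parabolic bundles}
We collect the results that we quote. The Hecke eigensheaf $A$ of $\pi$ is the one of \cite{FS21}, see also \cite{ALB21}. We obtain it with de Rham coefficients from Scholze's motivic version \cite{Sch25} of \cite{FS21} and Aoki's realization theorem \cite{Aok26}.

\subsubsection*{\S\ref{S3} Admissibility and Artin vanishing}
It is expected in \cite{RC24} that the smooth objects of the six functor formalism, here called \emph{suave}, are coadmissible. We prove the form of this that we need. We then define a $t$-structure on $\cP$, although $\cP$ is not presented as a quotient of a rigid space. The affine braid group acts on sheaves on $\cP$ by functors $\Delta_w$ and $\nabla_w$, and we prove the following (Theorem \ref{Artin}).

\begin{theorem}
On suave sheaves on $\cP$, the functors $\nabla_w$ are right $t$-exact and the functors $\Delta_w$ are left $t$-exact.
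\end{theorem}

\subsubsection*{\S\ref{S4} Coherent sheaves on the dual flag variety}
We construct a functor $\Phi$ from $D^b_{\mathrm{coh}}(\cB)$ to sheaves on $\cP$. The use of Wakimoto sheaves and Pl\"ucker relations is due to Arkhipov and Bezrukavnikov \cite{AB09}, and $\Phi(\cO_x)$ is an analogue of the baby Verma sheaves of \cite{ABBGM}. Their results do not cover our sheaf theory, so we give direct proofs.

\subsubsection*{\S\ref{S5} The representations $\Pi(\pi,x)$}
A skyscraper sheaf is unchanged by twisting with a line bundle. Hence $\Phi(\cO_x)$ can be built using only the $\nabla_w$, and also using only the $\Delta_w$. Artin vanishing then puts it in a single degree, and we deduce Theorem \ref{Main}.

\subsection*{Notations and conventions}
We put $N=n(n-1)/2$ and $\Lambda=\overline{\Q}_p$, seen as the solid ring which is the union of the finite extensions of $\Q_p$. Objects defined over such an extension are tacitly base changed to $\Lambda$. We use light solid modules and cohomological degrees, and all functors are derived. We write $\omega$ for the canonical bundle of $\Fl$. Admissibility and dimension are those of \cite{ST03}.

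We identify the dual group with $\widehat G=\GL(V)$. For $\lambda\in\Z^n$ dominant, $U_\lambda$ is its irreducible representation of highest weight $\lambda$, and $U_{\varpi_i}=\bigwedge^iV$. Let $\mathcal V_i\subset V\otimes\cO_\cB$ be the tautological bundles and $\cL_\lambda=\bigotimes_i(\mathcal V_i/\mathcal V_{i-1})^{\lambda_i}$. Thus $\Hom(\cL_\lambda,\cL_\mu)$ is $U_{\lambda-\mu}^\vee$ if $\lambda-\mu$ is dominant, and is zero otherwise. Other normalizations of the Langlands parameter replace $V$ by a twist or by its dual, which does not change $\cB$.

\section{Sheaves on the moduli of parabolic bundles}\label{S2}

In this section we fix the sheaf theory, recall the eigensheaf of $\pi$ and introduce the braid group action.

\subsection{Recollections on analytic de Rham stacks}

All arc-stacks are over $\mathbb C_p$ and quasi-finite dimensional as in \cite{ABLRS}. The de Rham stack of the base is the spectrum of $\Lambda$. We write $\cD(Y)=D(Y^{\dR})$. A sheaf is \emph{suave} if it is smooth over the base in the sense of \cite[\S3.1]{RC24}, and $\DD$ denotes its dual. Suave sheaves are stable under cones, retracts, cohomologically smooth pullback and proper pushforward. We use the following results.

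\begin{itemize}
\item[(D1)] \cite[\S\S1.2--1.3]{ABLRS}. The functor $(-)^{\dR}$ commutes with limits and colimits, and $(Y/H)^{\dR}=Y^{\dR}/H^{\sm}$ for $H$ locally profinite. The formalism $\cD$ satisfies excision. Proper maps of quasi-finite dimension are cohomologically proper, and \'etale maps are cohomologically \'etale.

\item[(D2)] \cite[Theorem D and \S1.3]{Aok26}, \cite[Remark 2.1]{Sch25}. There is a realization $\cD_{\mathrm{mot}}(-,\Lambda)\to\cD(-)$ of Berkovich motives, compatible with $\otimes$, $f^*$ and $f_!$. It is the Hyodo--Kato realization restricted to the point $\infty$ of the curve. In particular it preserves suave sheaves and their duals, and a vector bundle of rank $c$ over any untilt is cohomologically smooth with dualizing sheaf $1[2c]$.

\item[(D3)] \cite[\S6]{RC24}, \cite{RJRC23}. For a $p$-adic Lie group $H$, the category $D(*/H^{\la})$ is the full subcategory of locally analytic objects in solid representations of $H$. Suppose that $H$ acts on a smooth rigid space $X$ and that $\Lie H$ generates the tangent bundle. Then $\gamma:X/H^{\la}\to X^{\dR}/H^{\sm}$ is a gerbe for the $\dagger$-group of the stabilizer $\mathfrak s$. It is cohomologically smooth with dualizing sheaf $\det\mathfrak s[\dim\mathfrak s]$, and the left adjoint $\gamma_\sharp$ of $\gamma^*$ is Lie algebra homology.
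\end{itemize}

\subsection{The Hecke eigensheaf}

Let $\Bun$ be the stack of rank $n$ bundles on the Fargues--Fontaine curve and $j$ the inclusion of its semistable locus. In degree $0$ this locus is $*/G$. Let $t$ be a uniformizer at $\infty$ and $\Hk$ the local Hecke stack of pairs of $B_{\dR}^+$-lattices. On a bounded part we replace the loop group by a finite dimensional quotient, as usual. Let $j_\lambda:\Hk_\lambda\to\Hk$ be the stratum of $(E,t^{-\lambda}E)$, and $d_\lambda$ the dimension of the corresponding Schubert cell.

The realization of geometric Satake \cite{Sch25} is a monoidal functor $U\mapsto S_U$ from representations of $\widehat G$ to $\cD(\Hk)$ with the following property.
\begin{itemize}
\item[(S)] The sheaf $S_{U_\lambda}$ is supported on $\Hk_{\leq\lambda}$ and equals $1[d_\lambda]$ on $\Hk_\lambda$. For $\mu<\lambda$, its restriction to $\Hk_\mu$ is a finite extension of sheaves $1[d_\mu+i]$ with $i\geq2$.
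\end{itemize}
We write $T_U$ for the Hecke operator on $\cD(\Bun)$ with kernel $S_U$.

\begin{proposition}\label{Eigen}
There is a sheaf $A=(A_d)_{d\in\Z}\in\cD(\Bun)$, with $A_d$ living in degree $d$ bundles, such that:
\begin{enumerate}
\item there are isomorphisms $T_UA\cong U\otimes A$, functorial and monoidal in $U$;
\item $A=j_!j^*A$;
\item $A_0=j_!\pi=j_*\pi$, and $A_0$ is suave with dual $j_!\pi^\vee$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first work with motivic sheaves over $\overline{\mathbb F}_p$. By \cite{Sch25} the Hecke operators exist there with their Weil--Deligne equivariance, and they realize to those of \cite{FS21}. For $\GL_n$ the Tate twists can be absorbed in the normalization of $S_U$. As in \cite[\S X.1]{FS21} we get an action of perfect complexes on the stack of $L$-parameters, in which $T_U$ is the action of the tautological bundle of $U$.

The component of the parameter $\varphi$ of $\pi$ is a $\mathbb G_m$-gerbe over a torus of unramified twists. Let $\varepsilon$ be its idempotent. On a non-basic stratum, $\varepsilon$ acts on the compact induction of the trivial representation of a compact open subgroup through an element of the Hecke algebra. This element can be computed $\ell$-adically, and it is zero by \cite[Theorem IX.7.2]{FS21}. By \cite[Theorem 3.1]{Sch25}, $\varepsilon$ then kills every sheaf vanishing on the semistable locus. If $\varepsilon$ is the identity on a sheaf $B$, it is invertible on the cones of $j_!j^*B\to B\to j_*j^*B$, so these cones vanish.

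By \cite[Theorem IX.7.4]{FS21}, functions on the stack of parameters act on $A_0=j_!\pi$ through the point $\varphi$. The sheaf $A_0$ has endomorphisms $\Lambda$ and no negative self-extensions. It is therefore a module over the residue field of $\varphi$, and the spectral action on $A_0$ factors through the residual gerbe $B\mathbb G_m$. Let $A_d$ be the image of $A_0$ under the line bundle of weight $-d$. On $B\mathbb G_m$ the tautological bundle of $U$ is $U$ itself, graded by the centre of $\widehat G$. This gives (1), and the previous paragraph gives (2). The sheaf $A_0$ is suave by \cite[Theorem 3.1 (v)]{Sch25}, with dual $j_*\pi^\vee=j_!\pi^\vee$.

Finally we pull back to $\mathbb C_p$ and apply (D2). The equality $A_0=j_*\pi$ persists because $A_0$ is the dual of $j_!\pi^\vee$.
\end{proof}

\subsection{The braid group action}\label{Braid}

Let $\cP$ be the stack of chains $E_\bullet=(E_i)_{i\in\Z}$ of rank $n$ bundles such that $E_i/E_{i-1}$ is a line at $\infty$ and $E_{i+n}=E_i(\infty)$. The map $u:\cP\to\Bun$, $E_\bullet\mapsto E_0$, is a fibration in flag varieties. We write $\cP^0$ for the part where $\deg E_0=0$. It contains $\Fl/G$ as the open locus where $E_0$ is semistable.

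Let $\varrho$ be the automorphism of $\cP$ which shifts the indices. For $i\in\Z/n$ let $q_i$ be the $\mathbb P^1$-bundle which forgets the terms $E_{i+n\Z}$, and put
\[
\Delta_iF=\mathrm{cofib}(q_i^*q_{i*}F\to F),\qquad \nabla_iF=\mathrm{fib}(F\to q_i^*q_{i*}F[2]).
\]
These functors preserve suave sheaves and are exchanged by $\DD$.

The next facts are standard, see \cite{AB09}; their proofs only use the Bruhat decomposition and the cohomology of the affine line. For $w$ in the extended affine Weyl group, let $\Delta_w$ be pullback followed by $!$-pushforward along the correspondence of chains in relative position $w$, shifted by $[\ell(w)]$. For a simple reflection $s_i$ this is $\Delta_i$, with inverse $\nabla_i$. One has $\Delta_w\Delta_{w'}=\Delta_{ww'}$ when lengths add. We put $\nabla_w=\Delta_{w^{-1}}^{-1}$. For $w\in S_n$ one has $\Delta_wu^*=u^*[-\ell(w)]$.

Choose a basis $(e_l)$ of $E_0$ at $\infty$ such that $E_i/E_0$ is spanned by $t^{-1}e_1,\dots,t^{-1}e_i$. Let $\tau_\lambda$ be the relative position of $(E_\bullet,t^{-\lambda}E_\bullet)$. For $\lambda$ dominant put $\theta_\lambda=\Delta_{\tau_\lambda}$. This extends to all $\lambda\in\Z^n$ with $\theta_\lambda\theta_\mu\cong\theta_{\lambda+\mu}$, and Bernstein's relation reads
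\begin{equation}\label{Bernstein}
\theta_{s_i\lambda}\cong\nabla_i\theta_\lambda\nabla_i\qquad\text{if }\lambda_i-\lambda_{i+1}=1.
\end{equation}
If $\lambda$ is regular dominant, then $\tau_\lambda=y_\lambda w_0$ with lengths adding, where $w_0$ is the longest element of $S_n$.

\section{Admissibility and Artin vanishing}\label{S3}

We define a $t$-structure which only depends on the underlying diamond, and compare it on explicit charts with coherent cohomology.

\subsection{Connective sheaves}

\begin{definition}
Let $X$ be a Berkovich space as in \cite{ABLRS}. An object $M\in D(X)$ is \emph{connective} if $R\Gamma_c(W,M)\in D^{\leq0}$ for every open $W\subset|X|$.
\end{definition}

Compactly supported cohomology is a cosheaf. So this condition is local, and it can be checked on a basis of opens stable under finite intersections.

\begin{lemma}\label{Conn}
Let $M\in D(X)$ and let $f:X'\to X$ be a map of Berkovich spaces.
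\begin{enumerate}
\item If $M$ is connective and $M'$ has stalks in $D^{\leq0}$, then $M\otimes M'$ is connective.
\item If $M$ is connective and the fibers of $|f|$ have cohomological dimension $\leq c$, then $f^*M[c]$ is connective.
\item Suppose that $f$ is an \'etale surjection, a profinite torsor over a perfectoid space, a base change of the perfectoid toric tower, or the extension of scalars from $\Lambda$ to $\mathbb C_p$. Then $M$ is connective if and only if $f^*M$ is.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The space $|X|$ is locally finite dimensional. Hence $M'$ is generated under colimits by extensions by zero of sheaves $\cO_W\otimes P$, with $P$ a projective solid module.

(2) We have $R\Gamma_c(W,f^*M)=R\Gamma_c(X,M\otimes f_!\cO_W)$, and the stalks of $f_!\cO_W$ lie in $D^{\leq c}$. Now apply (1).

(3) One direction is (2) with $c=0$. Conversely, locally we may assume that $f$ is proper and that $\cO\to f_*\cO$ is a filtered colimit of split injections. For a profinite torsor over a perfectoid space, a splitting is obtained by composing retractions at finite levels; by almost purity their norms can be chosen with bounded product. Then $R\Gamma_c(W,M)\to R\Gamma_c(f^{-1}W,f^*M)$ is injective on cohomology.
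\end{proof}

A \emph{perfectoid chart} of an arc-stack $Y$ is a surjection from a perfectoid space which is a composite of \'etale maps and of torsors under second countable locally profinite groups. We call $Y$ an \emph{orbifold} if it has one.

\begin{definition}
For an orbifold $Y$, let $\cD(Y)^{\leq0}$ consist of the sheaves whose pullback along $X\to X^{\dR}\to Y^{\dR}$ is connective, where $X$ is a perfectoid chart.
\end{definition}

By Lemma \ref{Conn} (3) this does not depend on $X$. If $Y=(X\times Z)/H$, with $X$ perfectoid or absent and $Z$ a rigid space locally open in an affine space, it can also be tested on $X\times Z$. The category $\cD(Y)^{\leq0}$ is presentable and stable under colimits and extensions, so it defines a $t$-structure. We call its two halves connective and coconnective.

For a classical point $y$ of the curve, let $\A^1_y$ be the affine line over the residue field of $y$. Let $\widetilde D$ be the perfectoid disc of sections of $\cO(1)$, and let $t_y$ be a section vanishing at $y$. Then $\A^1_y=\widetilde D/\Q_pt_y$, and $\widetilde D/\Z_pt_\infty$ is the rigid open disc. A map is \emph{elementary of dimension $c$} if it is a composite of \'etale maps and of vector bundles over untilts, of total rank $c$.

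\begin{lemma}\label{Exact}\leavevmode
\begin{enumerate}
\item Let $H$ be a profinite group acting on an orbifold $Y$, let $H_0$ be a closed subgroup, and let $g:Y/H_0\to Y/H$. Then $g_*$ is $t$-exact and conservative.
\item If $f:Y'\to Y$ is elementary of dimension $c$ and $Y$ is an orbifold, then $f^*[c]$ is $t$-exact.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A chart $X$ of $Y$ is a chart of both quotients. So $g^*$ is right $t$-exact and $g_*$ is left $t$-exact. For $W\subset X$ open, $R\Gamma_c(W,g_*F)$ is a direct summand of the sections of a sheaf on the profinite set $H$ whose stalks are the $R\Gamma_c(W,h^*F)$. Hence $g_*$ is right $t$-exact. It is conservative because $g^{\dR}$ is affine.

(2) Right $t$-exactness follows from Lemma \ref{Conn} (2), since a disc has cohomological dimension $1$. It remains to see that the left adjoint $f_![c]$ is right $t$-exact. For $f$ \'etale this is clear. So we may assume that $f$ is $X\times\A^1_y\to X$, with $X$ perfectoid.

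Let $F$ be connective on $X\times\A^1_y$. By the \'etale case, it is a colimit of $!$-pushforwards of connective sheaves on $X\times\widetilde D/\Z_pt_y$. Each of these is a retract of the pushforward of its pullback to $X\times\widetilde D$. It therefore suffices to treat a connective sheaf on $X\times\widetilde D$. Its pushforward to $X\times\widetilde D/\Z_pt_\infty$ is connective by (1). On this relative rigid disc, $!$-pushforward to $X$ is computed by a de Rham complex in degrees $0$ and $1$.
\end{proof}

\subsection{Finiteness of suave sheaves}\label{Local}

Let $k\geq0$. Let $\Omega\subset\A^k$ be defined by finitely many polynomial inequalities $|h_l|<1$, where multiples of the coordinates $z_i$ are among the $h_l$. Let $H_1$ be a compact group of affine transformations of $\Q_p^k$ which preserves $\Omega$ and contains a lattice of translations. Let $K\subset G$ be compact open, and put
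\[
H=H_1\times K,\qquad e=\dim H,\qquad \cS=\Omega/H^{\la}.
\]
We freely shrink $H$, and we assume that it is uniform. We suppress twists by characters of $H$, which are trivial when $k=0$.

Choose an $H$-stable closed polydisc $Z_0$ containing the closure of $\Omega$ in its interior, and put $\cA=\cO(Z_0)\rtimes\Lambda_\square[H]$. By (D3), the functor $R\Gamma_c(\Omega,-)$ identifies $D(\cS)$ with a full subcategory of $D(\cA)$. We use this to speak of the cohomology of objects of $D(\cS)$.

For $Z=\{|h_l|\leq s\}$ and $r,s\in p^{\Q}$ tending to $1$ from below, consider the Banach algebras
\[
R=\cO(Z)\mathbin{\widehat\rtimes}D_r(H),
\]
where $D_r(H)$ is as in \cite[\S4]{ST03}. For $H$ small, it acts trivially modulo $p$ on the natural ring of definition $\cO(Z)^\circ$. Hence, over a sufficiently large finite extension $L$ of $\Q_p$, the algebra $R$ has a unit ball $R^\circ$ whose reduction is a commutative polynomial ring over $\cO(Z)^\circ/\mathfrak m_L$. In particular $R^\circ$ is noetherian. All $R$-modules belong to $D(\cS)$. Duals $(-)^\vee$ are taken over $L$ and then base changed to $\Lambda$.

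\begin{proposition}\label{Finite}
Let $\Theta\in D(\cS)$ be suave. Then $\Theta=\varinjlim_RM_R^\vee$ for perfect complexes $M_R$ of $R$-modules. In particular $H^j(\Theta)=\varinjlim_R(H^{-j}M_R)^\vee$.

If $k=0$, the complex attached to $\DD\Theta$ is $R\Hom_R(M_R,R)$. If moreover $\Theta$ is defined over a finite extension of $\Q_p$, every $H^j(\Theta)$ is admissible.
\end{proposition}

\begin{proof}
Let $\mathcal I\in D(\cS\times\cS)$ be the kernel of the identity functor. As a bimodule it is $R\Gamma_c(\Omega,\cO)\otimes C^{\la}(H)=\varinjlim_RR^\vee[-k]$. By Poincar\'e duality for $H$, we have $\mathcal I\otimes_\cA Y=Y[e]$ for all $Y\in D(\cS)$.

Put $P_R=R\otimes_\cA\Theta$, and let $Y$ be an $R$-module. Suaveness gives the first equality in
\begin{equation}\label{Dualizable}
R\Hom_R(P_R,Y)=R\Hom_{\cA\otimes\cA}(\mathcal I,\DD\Theta\otimes Y)=R\Hom_{\cA\otimes\cA}(\cA[e],\DD\Theta\otimes Y).
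\end{equation}
The second holds because $\mathcal I$ and $\cA[e]$ have the same base change to $R$ in the second variable. The bimodule $\cA$ is perfect, by the Koszul resolution of the diagonal and the Lazard--Serre resolution. So \eqref{Dualizable} commutes with colimits in $Y$ and with tensoring by solid modules. This means that $P_R$ is dualizable.

We show that $P_R$ is perfect by the usual Fredholm argument, cf. \cite{And21}. It is compact, so its top cohomology is the image of a map $f$ from a shift of $Q=R\otimes S$, with $S$ compact projective. Since $R$ is Banach and $P_R$ is dualizable, $R\underline{\Hom}(S,P_R)=S^\vee\otimes P_R$. Hence $f=f\circ v$ for a trace class endomorphism $v$ of $Q$. Write $v=v_0+v_1$, where $v_0$ factors through a finite free module and $1-v_1$ is invertible. Then $f=fv_0(1-v_1)^{-1}$, so the top cohomology is finitely generated. Killing it and iterating, we write $P_R$ as a sequential colimit of perfect complexes. By compactness it is perfect.

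Put $M_R=R\Hom_R(P_R,R)[k+e]$. It descends to a finite extension of $\Q_p$, and
\[
\Theta=\mathcal I\otimes_\cA\Theta[-e]=\varinjlim R^\vee\otimes_RP_R[-k-e]=\varinjlim M_R^\vee.
\]
Complexes of finitely generated $R$-modules are strict, which gives the formula for $H^j(\Theta)$.

Let $k=0$. The formula for $\DD\Theta$ is \eqref{Dualizable} with $Y=R$. The $M_R$ are compatible with base change, and the transition maps of the $D_r(K)$ are flat \cite[Theorem 4.9]{ST03}. So the modules $H^{-j}M_R$ define a coadmissible module, whose dual is $H^j(\Theta)$.
\end{proof}

\subsection{Localization}

Let $\cX=(\Omega\times\Fl)/H$, and consider the maps
\[
\cX^{\dR}\xleftarrow{\ \gamma\ }(\Omega\times\Fl)/H^{\la}\xrightarrow{\ a\ }\cS.
\]
The stabilizer is $\mathfrak s\oplus\fb$. Here $\fb$ is the bundle of Borel subalgebras, with $\det\fb=\omega$, and $\mathfrak s$ is isomorphic to the constant Lie algebra of linear parts of $H_1$. Define
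\[
\Gamma(F)=a_*(\omega\otimes\gamma^*F),\qquad \Loc(\Theta)=\gamma_\sharp(\omega^{-1}\otimes a^*\Theta).
\]
Then $\Loc$ is left adjoint to $\Gamma$, and $\Gamma$ preserves suave sheaves. The next two lemmas are a form of Beilinson--Bernstein localization \cite{BB81,Ard21} with parameters.

\begin{lemma}\label{BB}
The counit $\Loc\Gamma F\to F$ is identified with $\gamma_\sharp1\otimes F\to F$. Its fiber is a finite extension of objects $F[i]$ with $i\geq1$. Moreover, $F$ is a retract of a finite extension of objects $\Loc\Gamma F[i]$ with $i\geq0$.
\end{lemma}

\begin{proof}
The counit of $a$ gives a map $\Loc\Gamma F\to\gamma_\sharp\gamma^*F$, which comes from a map of kernels on $(\Fl\times\Fl)^{\dR}$. The parameters contribute the same factor to both sides. The kernels are equivariant for the algebraic group $\GL_n$, so by excision it suffices to compare their stalks at one point $(\fb_1,\fb_2)$ of each orbit.

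Up to a shift, the first stalk is $R\Gamma(\fb_1,\omega_{\fb_2})$, where $\omega_{\fb_2}$ is the module of germs of $\omega$ at $\fb_2$. Let $\xi\in\fb_1\cap\fb_2$ be the sum of the positive coroots of $\fb_2$. Its action on the cochain complex is null-homotopic. On the other hand, $\xi$ acts diagonally on monomials, with eigenvalues in $\Z_{\geq0}$. The eigenvalue $0$ occurs only if $\fb_1=\fb_2$, and then only on constant terms. The $p$-adic size of $1/m$ is at most $m$, so $\xi$ is invertible on the part with nonzero eigenvalues. Hence the stalk vanishes if $\fb_1\neq\fb_2$. If $\fb_1=\fb_2$, it does not change when germs are replaced by their values. This proves the first claim.

The homology sheaves of $\gamma_\sharp1$ are constant, and $H_0=1$. So the cone $Q$ of $\gamma_\sharp1\to1$ is a finite extension of objects $1[i]$ with $i\geq2$. Since $R\Gamma(\cX^{\dR},1)$ is bounded, the map $1\to Q^{\otimes m}$ is zero for large $m$. Thus $1$ is a retract of its fiber, which is filtered by the $\gamma_\sharp1\otimes Q^{\otimes i}$.
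\end{proof}

\begin{lemma}\label{Flat}
If $\Theta\in D(\cS)$ is suave, then $\Loc(H^j\Theta)$ is connective for all $j$.
\end{lemma}

\begin{proof}
Since $\mathfrak s$-homology is right exact, it suffices to treat the chain complex $C_\bullet(\fb,\omega^{-1}\otimes a^*H^j\Theta)$ on $\Omega\times\Fl$. Put $Y=\mathbb P^k\times\Fl$. Consider the opens $W=\{|f_i|<|g|\}\subset\Omega\times\Fl$, where $g$ and the $f_i$ are sections without common zeros of a very ample line bundle on $Y$. They form a basis stable under intersections. Each $W$ is Stein, and is exhausted by affinoids $W'=\{|f_i|\leq|\alpha g|\}$.

We use Serre duality, the Koszul resolution of the diagonal of $Z_0$, and Proposition \ref{Finite}. They express the compactly supported cohomology on $W$ as the colimit, first over $R$ and then over $W'$, of the duals of complexes
\[
\cC^\bullet(W')\mathbin{\widehat\otimes}M\,[k+N],\qquad M=H^{-j}M_R.
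\]
Here $\cC^\bullet\otimes M$ is a complex of quasi-coherent sheaves on the algebraic variety $Y$, and each $\cC^i$ is an equivariant vector bundle. Up to a twist, it is the total complex of $C^\bullet(\fb,\omega\otimes M)$ and of the homogenized Koszul cochain complex of the $z_i\otimes1-1\otimes z_i$. Its differentials are $H$-equivariant, and linear over $\cO_Y$ and $\cO(Z)$. For fixed $W'$ the inner colimit does not depend on $H$, so we may shrink $H$ according to $W'$. We must show that $\cC^\bullet(W')\widehat\otimes M$ is strict, and exact in degrees $<k+N$.

The algebraic complex is exact in this range. Indeed, the Koszul complex has cohomology only in degree $k$. Moreover $C^i(\fb,\omega\otimes M)=C_{N+n-i}(\fb,\cO\otimes M)$, and this chain complex computes $\mathrm{Tor}^{U(\mathfrak g)}_\bullet(D_{\Fl},M)$. By \cite{BB81}, the sheaf $D_{\Fl}$ of algebraic differential operators is flat over the quotient of $U(\mathfrak g)$ by a central regular sequence of length $n$. So these Tor groups vanish in degrees $>n$.

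To pass to $W'$, let $S$ be the homogeneous coordinate ring of $Y$, over a large finite extension $L$. Let $S^\circ$ be generated by $g$, the $f_i/\alpha$ and a small lattice in degree $1$. The completion of $S^\circ[1/g]_0$ is then a ring of definition of $\cO(W')$. Choose finitely generated graded $S^\circ$-lattices for the $\cC^i$. After shrinking, $H$ acts trivially modulo $p$ on these lattices and on $S^\circ$. The graded ring $S^\circ\otimes R^\circ$, with the smash product multiplication, is complete in each degree, and its reduction is commutative of finite type. So it is graded noetherian.

Choose an $R^\circ$-lattice in $M$. After rescaling the terms, we obtain a $p$-torsion free model of $\cC^\bullet\otimes M$ by finitely generated graded $S^\circ\otimes R^\circ$-modules. The $p$-power torsion of its cohomology is bounded, and it stays bounded after inverting $g$ in the underlying $S^\circ$-modules. Therefore $p$-adic completion commutes with the cohomology of the localized complex. This gives strictness and the required exactness.
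\end{proof}

\begin{proposition}\label{Compare}
Let $F,F'\in\cD(\cX)$.
\begin{enumerate}
\item If $\Gamma F'\in D^{\leq-1}$ and $\Gamma F\in D^{\geq0}$, then $\Hom(F',F)=0$.
\item If $F$ is suave, it is connective if and only if $\Gamma F\in D^{\leq0}$, and coconnective if and only if $\Gamma F\in D^{\geq0}$.
\item The functor $\Gamma$ is fully faithful on the heart. The same holds for $\Fl/G$.
\end{enumerate}
\end{proposition}

\begin{proof}
Parts (1) and (3) follow from Lemma \ref{BB} by adjunction. The first two assertions of that lemma do not use that $K$ is compact.

For (2), note that $\Gamma$ is right $t$-exact by definition. By Lemma \ref{Conn} (2), $\Loc$ sends $D^{\leq0}$ to $\cD^{\leq k+N}$. With Lemma \ref{Flat} this shows that $\Loc(\tau^{\leq m}\Gamma F)\in\cD^{\leq m}$ for all $m$. So if $\Gamma F\in D^{\leq0}$, then $F$ is connective by Lemma \ref{BB}. If $F$ is coconnective, then $\Hom(\tau^{\leq-1}\Gamma F,\Gamma F)=0$ by adjunction, and hence $\Gamma F\in D^{\geq0}$. The converse follows from (1).
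\end{proof}

We also need the intertwining formula of \cite{BB83}.

\begin{lemma}\label{Intertwine}
Let $1\leq i<n$. Let $\mathcal E$ be a line bundle on $\Fl$ of degree $m\geq0$ along $q_i$, and put $\mathcal E'=\mathcal E\otimes\omega_{q_i}^{m+1}$. For all $F\in\cD(\cX)$,
\[
R\Gamma_c(\Omega\times\Fl,\mathcal E'\otimes\nabla_iF)\cong R\Gamma_c(\Omega\times\Fl,\mathcal E\otimes F).
\]
In particular $\Gamma(\nabla_{w_0}F)\cong R\Gamma_c(\Omega\times\Fl,F)$.
\end{lemma}

\begin{proof}
Write $h$ for the map from a space to its de Rham stack, and $q=q_i$. The operator $\partial^{m+1}$ is surjective on germs, so there is a fiber sequence
\[
q^*h_*q_*\mathcal E\to h_*\mathcal E\to h_*\mathcal E'.
\]
Its boundary map is adjoint to the isomorphism $R^1q_*\mathcal E'\cong q_*\mathcal E$. It is thus the unit $h_*\mathcal E'\to q^*q_*h_*\mathcal E'[2]$, and $h_*\mathcal E=\nabla_ih_*\mathcal E'$. We conclude by the projection formula, since the kernel of $\nabla_i$ is symmetric. For the last claim, pass from $\cO$ to $\omega$ along a reduced word for $w_0$.
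\end{proof}

\subsection{Artin vanishing}

An \emph{atlas} of $\cP$ is a jointly surjective family of elementary maps from orbifolds.

\begin{lemma}\label{Atlas}
Choose distinct points $y_1,y_2,\dots$ of the curve such that $t_{y_i}$ has value $1$ at $\infty$. Then $\cP$ has an atlas by copies of the stacks
\[
\mathcal Z_m=\Big(\prod_{i=1}^m(\A^n_{y_i}\setminus0)\times\Fl\Big)\Big/G.
\]
\end{lemma}

\begin{proof}
Such points exist, since we can add to one section any element of $\Q_pt_\infty$. Consider chains $E_\bullet$ together with nonzero linear forms on the fibers of $E_0$ at $y_1,\dots,y_m$, such that the common kernel is semistable of a given integer slope $l$. This stack is elementary over $\cP$. Viewing $E_0$ as an extension of a torsion sheaf by $\cO(l)^n$ identifies it with $\mathcal Z_m$.

For surjectivity, take a geometric point and an integer $l$ below all the slopes of $E_0$. Twisting, assume $l=0$. A summand $\cO(d/h)$ with $d>0$ is the pushforward of $\cO(d)$ from the unramified cover of degree $h$. Hence, for any point $y$, it contains a subsheaf $\cO^h$ which does not generate its fiber at $y$. So if $E_0$ is not trivial, it has a modification of colength $1$ at $y$ whose slopes are still $\geq0$. Repeating this at $y_1,y_2,\dots$ we reach the trivial bundle.
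\end{proof}

We say that $F\in\cD(\cP)$ is connective, resp. coconnective, if $f^*F[c]$ is so for every map $f$ of an atlas, where $c$ is the dimension of $f$. By Lemma \ref{Exact} (2), applied to fiber products, this does not depend on the atlas. In particular both notions are preserved by $\varrho$.

\begin{theorem}[Artin vanishing]\label{Artin}
Let $F\in\cD(\cP)$ be suave and let $w$ be in the extended affine Weyl group. If $F$ is connective, so is $\nabla_wF$. If $F$ is coconnective, so is $\Delta_wF$.
\end{theorem}

\begin{proof}
Since $\varrho$ conjugates $s_0$ to $s_1$, we may assume $w=s_i$ with $1\leq i<n$. We first reduce to a stack $\cX$ as above.

Put $k=nm$ and lift a point of $\mathcal Z_m$ to $\widetilde D^k\times\Fl$. Evaluation at $\infty$ is a $G$-equivariant torsor $\widetilde D^k\to\A^k$ under $\Q_p^kt_\infty$. So the point has arbitrarily small neighbourhoods $\widetilde\Omega$ in $\widetilde D^k$ which are torsors under a lattice $\Xi'\subset\Q_p^kt_\infty$ over an open $\Omega$ as in \S\ref{Local}. Choose a small lattice $\Xi\subset\bigoplus_l\Q_p^nt_{y_l}$ and a small compact open $K\subset G$ preserving $\widetilde\Omega$, with $K$ normalizing $\Xi$ and $\Xi'$. By the choice of the $y_l$, the group $\Xi$ acts on $\A^k$ by a lattice of translations. With $H_1=\Xi\rtimes K$ we get maps
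\[
\mathcal Z_m\longleftarrow(\widetilde\Omega\times\Fl)/H_1\xrightarrow{\ g\ }(\Omega\times\Fl)/(H_1\times K)=\cX.
\]
The left map is \'etale. The map $g$ is as in Lemma \ref{Exact} (1), for the subgroup $H_1$ of $((\Xi\times\Xi')\rtimes K)\times K$. Thus $g_*$ is $t$-exact and conservative. It also preserves suave sheaves and commutes with $\Delta_i$ and $\nabla_i$. We may therefore work on $\cX$.

By Lemma \ref{Intertwine} with $\mathcal E'=\omega$, the functor $\Gamma\nabla_i$ is right $t$-exact on all of $\cD(\cX)$. If $F$ is suave and connective, Proposition \ref{Compare} (2) shows that $\nabla_iF$ is connective. If $F$ is suave and coconnective and $F'\in\cD^{\leq-1}$, then
\[
\Hom(F',\Delta_iF)=\Hom(\nabla_iF',F)=0
\]
by Proposition \ref{Compare} (1) and (2).
\end{proof}

\section{Coherent sheaves on the dual flag variety}\label{S4}

We first compute with Hecke kernels, and then let them act on the eigensheaf.

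\subsection{Wakimoto sheaves}

Let $\mathcal H$ be the local Hecke stack of pairs formed by a chain of lattices $E_\bullet$ and a lattice $E'$. We still write $u:\mathcal H\to\Hk$ for the map remembering $(E_0,E')$. We consider sheaves on $\mathcal H$ with bounded support. The functors of \S\ref{Braid} act on them through $E_\bullet$. They commute with convolution by $S_U$ in the variable $E'$, which we denote by $X\mapsto X*U$. Let $\delta$ be the constant sheaf on $\{E'=E_0\}$, and put
\[
J_\lambda=\theta_\lambda\delta.
\]

Let $\Sph\subset\cD(\Hk)$ be the triangulated hull of the $S_U$. The cohomology of $B\GL_n$ is $\Lambda$ in degree $0$, and vanishes in negative and in odd degrees. By rigidity and (S), $\Hom(S_U,S_{U'}[i])$ is therefore $\Hom_{\widehat G}(U,U')$ for $i=0$, and is zero for $i<0$ and $i=1$. So $\Sph$ has a bounded $t$-structure with heart $\mathrm{Rep}(\widehat G)$. By (S) and induction on $\lambda$, the sheaf $j_{\lambda!}1[d_\lambda]$ lies in $\Sph^{\leq0}$ and has $H^0=U_\lambda$.

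\begin{lemma}\label{Dominant}
If $\lambda-\mu$ is dominant, then $\Hom(J_\lambda,J_\mu*U[i])$ is zero for $i<0$ and is $\Hom_{\widehat G}(U_{\lambda-\mu},U)$ for $i=0$.
\end{lemma}

\begin{proof}
Applying $\theta_{-\mu}$, we may assume $\mu=0$. Then $\delta*U=u^*S_U$, and $u^*$ has left adjoint $u_![2N]$. Let $P_\lambda$ be the parabolic subgroup of $\lambda$ and $N_\lambda=\dim\GL_n/P_\lambda$. The cell of $\tau_\lambda$ maps onto the smallest Iwahori orbit over $\Hk_\lambda$, and the fibers are affine spaces of dimension $N_\lambda$. So $J_\lambda$ is the extension by zero of $1[d_\lambda-2N_\lambda]$ from this orbit. The orbit is a bundle over $\Hk_\lambda$ in flag varieties of dimension $N-N_\lambda$. Hence $u_!J_\lambda[2N]$ is an extension of $j_{\lambda!}1[d_\lambda]$ by objects $j_{\lambda!}1[d_\lambda+2i]$ with $i>0$. It lies in $\Sph^{\leq0}$ and has $H^0=U_\lambda$.
\end{proof}

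\begin{lemma}\label{Heart}
The extension closure $\mathcal J$ of the $J_\nu$ is the heart of a bounded $t$-structure on their triangulated hull, and its simple objects are the $J_\nu$. It is stable under $*U$, and $J_\nu$ has multiplicity $\dim U(\nu-\mu)$ in $J_\mu*U$, where $U(-)$ denotes a weight space.
\end{lemma}

\begin{proof}
The sheaf $\delta*U_{\varpi_i}$ is the constant sheaf $1[i(n-i)]$ on a Grassmannian. Filter it by the $*$-extensions of its $!$-restrictions to Schubert cells. The closed cell contributes $J_{\varpi_i}$. The cell of a minimal coset representative $w$ contributes $\nabla_wJ_{\varpi_i}[\ell(w)]$, which is $J_{w\varpi_i}$ by \eqref{Bernstein}. The open cell gives the last quotient. The same applies to the duals of the $U_{\varpi_i}$ and to powers of the determinant.

Let $\lambda$ be dominant, and let $U$ be a tensor product of such representations with highest weight $\lambda$. Iterating the previous filtration, we get a map
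\[
\epsilon:J_{\nu+\lambda}*U^\vee\to J_\nu
\]
whose fiber is an extension of objects $J_{\nu'}$ with $\nu'>\nu$ in the root order. By Lemma \ref{Dominant}, $\epsilon$ factors through the summand $J_{\nu+\lambda}*U_\lambda^\vee$.

We claim that $\Hom(J_\nu,\delta[i])=0$ if $i<0$, or if $i=0$ and $\nu\neq0$. Choose $\lambda$ with $\nu+\lambda$ dominant. We have $R\Hom(J_\nu,\delta)=R\Hom(J_{\nu+\lambda},J_\lambda)$, and by supports this vanishes unless $\nu\leq0$. So we can argue by descending induction on $\nu$. For $i\leq0$, the induction hypothesis shows that $\epsilon$ induces an injection
\[
\Hom(J_\nu,\delta[i])\hookrightarrow\Hom(J_{\nu+\lambda},\delta*U_\lambda[i]).
\]
The claim follows from Lemma \ref{Dominant}.

Thus the $J_\nu$ have no negative extensions, have endomorphisms $\Lambda$, and admit no nonzero maps to one another. This implies the first assertion. The others have been shown for tensor products of minuscule representations. They follow in general, since every irreducible $U$ is a summand of such a product and these products span the representation ring.
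\end{proof}

For $\lambda-\mu$ dominant, choose a generator $g_{\lambda\mu}$ of the line $\Hom(J_\lambda,J_\mu*U_{\lambda-\mu})$. It is a monomorphism in $\mathcal J$. By Lemma \ref{Dominant}, $(g_{\mu\nu}*U_{\lambda-\mu})\circ g_{\lambda\mu}$ is a nonzero multiple of $g_{\lambda\nu}$ followed by the Cartan inclusion. These scalars form a $2$-cocycle on the filtered preorder of weights, whose nerve is contractible. We rescale the $g_{\lambda\mu}$ so that all the scalars are $1$.

Sending the canonical map $\cL_\lambda\to\cL_\mu\otimes U_{\lambda-\mu}$ to $g_{\lambda\mu}$ now defines an additive functor
\[
J:\cL_\lambda\otimes U\longmapsto J_\lambda*U
\]
on these equivariant bundles and their equivariant maps. It commutes with tensoring by $U$. It is bijective on maps from $\cL_\lambda\otimes U$ to $\cL_\mu\otimes U'$ whenever $\lambda-\mu$ is dominant.

\begin{lemma}\label{Koszul}
The functor $J$ sends bounded exact complexes to exact complexes in $\mathcal J$.
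\end{lemma}

\begin{proof}
Let $\mathcal K^\bullet$ be such a complex, and fix $\nu$. For $\lambda$ sufficiently dominant put $Q=J_{\nu+\lambda}*U_\lambda^\vee$. Let $J_{\nu'}$ be a constituent of some $J(\mathcal K^i)$. By Lemma \ref{Dominant}, $\Hom(Q,J_{\nu'})$ is $\Lambda$ if $\nu'=\nu$ and is zero otherwise. So $\dim\Hom(Q,X)\leq[X:J_\nu]$ for every subquotient $X$ of $J(\mathcal K^i)$. Equality holds for $X=J(\mathcal K^i)$, because $U_{\lambda+\nu-\mu}$ has multiplicity $\dim U(\nu-\mu)$ in $U_\lambda\otimes U$ for large $\lambda$.

The complex
\[
\Hom(Q,J(\mathcal K^\bullet))=\big(U_\lambda\otimes H^0(\cB,\cL_{-\nu-\lambda}\otimes\mathcal K^\bullet)\big)^{\widehat G}
\]
is exact by Serre vanishing. Hence the multiplicities of $J_\nu$ in the images of the two differentials adjacent to $J(\mathcal K^i)$ add up to at least $[J(\mathcal K^i):J_\nu]$. So $J_\nu$ does not occur in the cohomology.
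\end{proof}

\subsection{The functor $\Phi$}

A sheaf $X$ on $\mathcal H$ is the kernel of a functor $B\mapsto X\star B$ from $\cD(\Bun)$ to $\cD(\cP)$. We have $\delta\star B=u^*B$ and $(X*U)\star B=X\star T_UB$. Put
\[
L_\lambda=(J_\lambda\star A)[N]\big|_{\cP^0}.
\]
If $\lambda$ is in the root lattice, then $L_\lambda=\theta_\lambda L_0$ with $L_0=u^*j_!\pi[N]$. We fix a regular dominant element $\lambda_0$ of the root lattice.

\begin{theorem}\label{Functor}
There is an exact functor $\Phi:D^b_{\mathrm{coh}}(\cB)\to\cD(\cP^0)$ with $\Phi(\cL_\lambda)=L_\lambda$.
\end{theorem}

\begin{proof}
The sheaf $J_\nu$ is built from constant sheaves on Iwahori orbits, so $u_*J_\nu\in\Sph$. By Lemma \ref{Heart} and adjunction it lies in $\Sph^{\geq0}$. Each $A_d$ is a summand of some $T_UA_0$, so by Proposition \ref{Eigen} it has no negative self-extensions. Since $R\Hom(L_\mu,L_\lambda)$ is a component of $R\Hom(A,u_*J_{\lambda-\mu}\star A)$, the $L_\lambda$ have no negative extensions between them.

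The map $g_{\lambda\mu}$ and the eigen-isomorphism give a map $L_\lambda\to L_\mu\otimes U_{\lambda-\mu}$. Contracting it with elements of $U_{\lambda-\mu}^\vee$, we obtain an additive functor on sums of line bundles on $\cB$, with all their morphisms. The mapping spaces between the $L_\lambda$ are discrete, so it extends to an exact functor $\Phi$ on the homotopy category of bounded complexes of such sums.

It remains to see that $\Phi$ kills every exact complex $\mathcal K$. Indeed, $D^b_{\mathrm{coh}}(\cB)$ is the idempotent completion of the quotient by these complexes. Write the Koszul complex of the surjection $\cL_{\lambda_0}\otimes U_{\lambda_0}^\vee\to\cO$ as the cone of a map $\mathcal I\to\cO$. By Lemma \ref{Koszul}, $\Phi$ kills all its twists. So $\Phi$ inverts $\mathcal I^{\otimes m}\otimes\mathcal K\to\mathcal K$. For large $m$ this map is null-homotopic by Serre vanishing, and hence $\Phi(\mathcal K)=0$.
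\end{proof}

Fix $x\in\cB(\Lambda)$. By Bertini's theorem there are $N$ sections of $\cL_{-\lambda_0}$ whose common zero scheme $Z$ is finite, reduced and contains $x$. Then $\cO_x$ is a summand of $\cO_Z$. For every $m\in\Z$, the twisted Koszul complex gives a resolution
\begin{equation}\label{Resolution}
\cO_Z\cong\big[\cL_{(m+N)\lambda_0}\to\cdots\to\cL_{(m+1)\lambda_0}^{\oplus N}\to\cL_{m\lambda_0}\big]
\end{equation}
in degrees $-N,\dots,0$.

For $\mu$ in the root lattice, define a complex of smooth representations of $G$ by
\[
\Psi_\mu(\mathcal F)=j^*u_*\theta_{-\mu}\Phi(\mathcal F)[-N].
\]
The unit map $\pi\to\Psi_\mu(\cL_\mu)$ induces a natural map $\pi\otimes\Hom(\cL_\mu,\mathcal F)\to H^0\Psi_\mu(\mathcal F)$.

\begin{proposition}\label{Fibers}
We have $\Psi_\mu(\cO_x)\in D^{\geq0}$ and $\pi\otimes\Hom(\cL_\mu,\cO_x)\xrightarrow{\sim}H^0\Psi_\mu(\cO_x)$. In particular, $\Phi$ does not kill any nonzero map from a vector bundle to $\cO_x$.
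\end{proposition}

\begin{proof}
Let $E^b_\lambda=H^b(u_*J_{\lambda-\mu})\in\mathrm{Rep}(\widehat G)$, which is zero for $b<0$. By Proposition \ref{Eigen} we have $H^b\Psi_\mu(\cL_\lambda)=\pi\otimes E^b_\lambda$. The maps $g_{\lambda\lambda'}$ make $\bigoplus_{m\geq0}E^b_{-m\lambda_0}$ a $\widehat G$-equivariant graded module over the homogeneous coordinate ring of $\cB$. The associated quasi-coherent sheaf $\mathcal E^b$ is equivariant, and hence flat. Since $J$ is bijective on the relevant maps, $\mathcal E^0=\cL_\mu^{-1}$.

Choose a section $f$ of $\cL_{-\lambda_0}$ with no zero on $Z$. Compute $\Psi_\mu(\cO_Z)$ by \eqref{Resolution}, and pass to the colimit $m\to-\infty$ along $f$. We get a spectral sequence whose $b$-th row is $\pi$ tensored with the Koszul complex of $Z$ with coefficients in $\mathcal E^b$, taken on the affine open $\{f\neq0\}$. By flatness each row is a resolution. So $H^b\Psi_\mu(\cO_Z)=\pi\otimes H^0(Z,\mathcal E^b|_Z)$, and we pass to the summand $\cO_x$.

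Finally, a nonzero map from a vector bundle to $\cO_x$ stays nonzero after composing with a suitable map from $\cL_{m\lambda_0}$, for $m$ large.
\end{proof}

\section{The representations $\Pi(\pi,x)$}\label{S5}

We now restrict to the open substack $\Fl/G$ of $\cP^0$ and take coherent cohomology.

\subsection{Construction}

\begin{definition}
For $\mathcal F\in D^b_{\mathrm{coh}}(\cB)$ we put
\[
\Pi(\mathcal F)=\Gamma\big(\Phi(\mathcal F)|_{\Fl/G}\big)=R\Gamma\big(\Fl,\omega\otimes\Phi(\mathcal F)\big)\in D(*/G^{\la}).
\]
\end{definition}

Since $R\Gamma(\Fl,\omega)=\Lambda[-N]$, we have $\Pi(\cO_\cB)=\pi$. Put $F_x=\Phi(\cO_x)$.

\begin{proposition}\label{Perverse}
The sheaf $F_x$ is suave, connective and coconnective. Moreover, $\DD F_x$ is connective and $\nabla_{w_0}\DD F_x$ is coconnective.
\end{proposition}

\begin{proof}
On $\Fl/G$ the sheaf $\pi[N]$ lies in the heart, by Proposition \ref{Compare} (2). By Proposition \ref{Eigen}, $L_0$ is suave and is both its $!$-extension and its $*$-extension. So $L_0$ is connective and coconnective. The same holds for $L_0'=\DD L_0$, which is attached to $\pi^\vee$.

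For $\lambda$ a positive multiple of $\lambda_0$ and $y=y_\lambda$, we have
\begin{align*}
L_\lambda&=\Delta_yL_0[-N], & L_{-\lambda}&=\nabla_{w_0}\nabla_{y^{-1}}L_0,\\
\DD L_\lambda&=\nabla_yL_0'[N], & \nabla_{w_0}\DD L_{-\lambda}&=\Delta_{y^{-1}}L_0'.
\end{align*}
By Theorem \ref{Artin}, the objects in the first row lie in $\cD^{\geq N}$ and $\cD^{\leq0}$, and those in the second row lie in $\cD^{\leq-N}$ and $\cD^{\geq0}$.

Apply \eqref{Resolution} with $m=1$. It shows that $F_x$ is a retract of an extension of objects $L_\lambda[i]$ with $0\leq i\leq N$. So $F_x$ is suave and coconnective, and $\DD F_x$ is connective. With $m=-N-1$, it shows that $F_x$ is a retract of an extension of objects $L_{-\lambda}[i]$ with $0\leq i\leq N$. So $F_x$ is connective, and $\nabla_{w_0}\DD F_x$ is coconnective.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{Main}]
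(1) By Propositions \ref{Perverse} and \ref{Compare}, the complex $\Pi(\pi,x)=\Gamma F_x$ is suave on $*/K^{\la}$ and sits in degree $0$. The Lie algebra acts through differential operators on $\omega\otimes F_x$, which gives the infinitesimal character.

For the field of definition, note that $\pi$ is defined over a finite extension $L$ of $\Q_p$. So the sheaves $\theta_\lambda L_0$ are defined on the form of $\cP^0$ over $L$. They are suave there, since this can be checked over $\Lambda$. They are also compact, since $\pi$ is compact among smooth representations. The thick subcategory that they generate over $\Lambda$ is therefore the colimit of those that they generate over finite extensions of $L$. Hence $F_x$ descends to a suave sheaf over such an extension, and $\Pi(\pi,x)$ is admissible by Proposition \ref{Finite}.

(2) By (D3) and $\det\fb=\omega$, the suave dual of $\Gamma F_x$ is $R\Gamma(\Fl,\DD F_x)[N+n]$. The complex $R\Gamma(\Fl,\DD F_x)$ lies in $D^{\leq0}$, because $\DD F_x$ is connective. By Lemma \ref{Intertwine} it equals $\Gamma(\nabla_{w_0}\DD F_x)$, so it also lies in $D^{\geq0}$.

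Let $M$ be the dual of $\Pi(\pi,x)$. Proposition \ref{Finite} now shows that $\mathrm{Ext}^i_{D_r(K)}(M_r,D_r(K))=0$ for all $i\neq N+n$ and all $r$. By part (3), $M\neq0$. So $M$ is Cohen--Macaulay of dimension $n^2-N-n=N$.

(3) Let $\sigma$ be a smooth representation of $G$, so that $\sigma=\Gamma(\sigma[N])$. By Lemma \ref{BB}, adjunction and Proposition \ref{Fibers},
\[
\Hom_G(\sigma,\Pi(\pi,x))=\Hom_{\Fl/G}(\sigma[N],F_x)=\Hom_G(\sigma,H^0\Psi_0(\cO_x))=\Hom_G(\sigma,\pi).
\]

(4) By (3) we may assume $\pi=\pi'$. We recover $x$ from the restriction of $F_x$ to $\Fl/G$. By Proposition \ref{Compare} (3), this restriction is determined by $\Pi(\pi,x)$.

We first claim that $\Phi(\mathcal V_i)$ is an extension by zero from $\Fl/G$. The sheaf $L_{\varpi_1}$ is a shift of the pullback of $A_1$ along $E_\bullet\mapsto E_1$. By Proposition \ref{Eigen} (2), it is extended by zero from the locus where $E_1\cong\cO(1/n)$. On this locus $E_0$ is semistable, since a proper subbundle of positive degree would have slope $>1/n$. By \eqref{Bernstein}, the sheaves $\Phi(\mathcal V_i/\mathcal V_{i-1})$ are obtained from $L_{\varpi_1}$ by shifts and by $\nabla_1,\dots,\nabla_{n-1}$. These functors do not change $E_0$, which proves the claim.

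By (3), there is a nonzero map $\iota:L_0\to F_x$ on $\Fl/G$, unique up to a scalar. It is the restriction of $\Phi(\cO\to\cO_x)$. A linear form $\ell\in V^\vee$ gives a map $\Phi(\ell):\Phi(\mathcal V_i)\to L_0$ which does not depend on $x$. By the claim, $\iota\circ\Phi(\ell)$ vanishes on $\Fl/G$ if and only if it vanishes on $\cP^0$. By Proposition \ref{Fibers}, this happens if and only if $\ell$ vanishes on the $i$-th step $x_i$ of the flag. Therefore
\[
x_i^\perp=\{\ell\in V^\vee:\ \iota\circ\Phi(\ell)=0\text{ on }\Fl/G\}
\]
for all $i$, and the right-hand side only depends on $\Pi(\pi,x)$.
\end{proof}

\begin{remark}
For $n=2$, the sheaf $F_x$ is the cone of a map $L_{\varpi_1}\to L_0$, and $L_{\varpi_1}$ is the extension by zero of the local system on the Drinfeld half plane defined by $A_1$. So $\Pi(\pi,x)$ is an extension, by $\pi$, of the dual of a space of functions on the Drinfeld tower. This is the shape of the Breuil--Strauch representation of \cite{DLB17}. We have not compared the two parametrizations by $\mathbb P^1$.
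\end{remark}

\end{document}
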